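\documentclass{amsart}

\usepackage{hyperref}
\usepackage{amssymb}

\newcommand{\Dav}{\mathsf{D}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Weighted Davenport constants and the sphere-packing exponent]{Constrained weighted Davenport constants and the exponent of the sphere-packing bound}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\s_{W,\le d}(G)$ be the least length that forces a sequence over a finite abelian group $G$ to have a zero-subsum with at most $d$ terms and weights in $W$. If $W$ contains $\pm1$, the sphere-packing bound gives $\s_{W,\le d}(G)\ll_d |G|^{1/\lfloor d/2\rfloor}$. We show in two settings that this exponent is attained up to an arbitrarily small loss. The first is the full set of weights, $d\le4$, and elementary $p$-groups of large rank, for a set of primes of positive density. Thus linear double-error-correcting codes over these prime fields come arbitrarily close to the Hamming redundancy. For these primes we also improve the known exponent for larger $d$. The second is every $d$ and every generic symmetric set of weights, with no restriction on the rank. In both settings we deduce asymptotic formulas for multi-wise weighted Davenport constants.
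\end{abstract}

\maketitle

\section{Introduction}

Every sufficiently long sequence over a finite abelian group $(G,+)$ has some terms that add up to $0$, and the Davenport constant of $G$ records how long is long enough. See \cite{GG} for this invariant and its many relatives.

Two of these relatives concern us here. The $d$-constrained Davenport constant asks for a zero-sum with at most $d$ terms, and the $m$-wise Davenport constant of Halter-Koch \cite{HK} asks for $m$ disjoint zero-sums. If the terms may be multiplied by weights from a set $W\subset\Z$, the two constants are denoted by $\s_{W,\le d}(G)$ and $\Dav_{W,m}(G)$.

For elementary $2$-groups they were related to binary codes by Cohen and Z\'emor \cite{CZ} and by Plagne and Schmid \cite{PS}. Marchan, Ordaz, Santos and Schmid \cite{MOSS} carried this over to $C_p^r$ and the full set of weights $A=\{1,\dots,p-1\}$. They point out two gaps. One is between the exponential lower and upper bounds for $\s_{A,\le3}(C_3^r)$. The other is a factor $2$ between their asymptotic bounds for $\Dav_{A,m}(C_p^r)$, of which one comes from a counting argument and the other from sphere packing. Both gaps lead to the question of how close one can get to the sphere-packing bound. For fixed $p$ and $d$, a greedy choice and sphere packing give
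\begin{equation}
\label{eq_gap}
p^{r/(d-1)}\ll \s_{A,\le d}(C_p^r)\ll p^{r/\lfloor d/2\rfloor}.
\end{equation}

The upper bound has the right order for $d=2$, for $p=2$, and for $p=3$ with $d=4$. For large $p$ and $d\ge3$ the published constructions are far from it. The exponents of $p^r$ that they reach are $2/3+o(1)$ for $d=3$, see Edel and Bierbrauer \cite{EB}; $3/7$ for $d=4$ and $1/3$ for $d=5$, due to Dumer \cite{Dumer}; and $1/(d-2+\frac1{d-1})$ in general, due to Yekhanin and Dumer \cite{YD}. Recently Yekhanin \cite{Y} found codes whose redundancy would correspond to the exponent $1/(d-2)$. They are not linear, and so they give no information on $\s_{A,\le d}(C_p^r)$.

We prove that for each $\eps>0$ there is a set of primes of positive density such that, for these primes and all large $r$,
\[
\s_{A,\le3}(C_p^r)\ge p^{(1-\eps)r},\qquad \s_{A,\le4}(C_p^r)\ge p^{(1-\eps)r/2}.
\]
By \eqref{eq_gap} the exponents $1$ and $1/2$ are best possible. With the same loss we reach $2/5$ for $d=5$, $2/9$ for $d=7$, and $1/(d-2)$ for every $d$. Our second main result covers all $d$: for generic symmetric sets of weights of any given size, the exponent of $\s_{W,\le d}(G)$ is $1/\lfloor d/2\rfloor$ up to $\eps$. It follows that for such weights, and $m$ a power of $|G|$, the sphere-packing estimate for $\Dav_{W,m}(G)$ is the correct one.

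We do not decide the factor $2$ in the range considered in \cite{MOSS}, where $r$ tends to infinity before $m$ does. For the full set of weights the exponent also remains undetermined for $d\ge5$, and our method does not apply to all large primes.

Section \ref{sec_prel} fixes notation, and Section \ref{sec_general} contains the precise statements and two general lemmas. In Section \ref{sec_caps} we construct large cap sets. We treat each of the $p-2$ ratios of a collinear triple separately, and then show that excluding all of them costs hardly more than excluding one. In Section \ref{sec_full} we pass from cap sets to larger $d$. Section \ref{sec_generic}, which is independent of the two before it, deals with generic weights by letting them act as automorphisms of a finite field. The multi-wise constants are the subject of Section \ref{sec_multi}.

\section{Preliminaries}
\label{sec_prel}

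We write $\N$ for the positive integers, $C_n$ for a cyclic group of order $n$, and $\exp(G)$ for the exponent of $G$. The group $C_p^r$ is identified with $\F_p^r$. For integers $a\le b$ we put $[a,b]=\{a,a+1,\dots,b\}$. The density of a set of primes is its natural density among all primes.

A $W$-weighted zero-subsum of a sequence $g_1\dots g_n$ over $G$ is a relation $\sum_{i\in I}c_ig_i=0$ with $\emptyset\ne I\subset[1,n]$ and $c_i\in W$. Its length is $|I|$, and several such relations are disjoint if their index sets are. Only the classes of the weights modulo $\exp(G)$ matter. A sequence over $C_p^r$ has no $A$-weighted zero-subsum of length at most $d$ exactly when any $d$ or fewer of its terms are linearly independent. This means that its terms are the columns of a parity check matrix of a code of minimal distance greater than $d$, see \cite[Section 4]{MOSS}.

Lines and affine spans in $\F_{p^n}$ are always taken over $\F_p$. We use three standard facts, for which we refer to \cite{LN}.
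\begin{itemize}
\item If $y_1,\dots,y_k\in\F_{p^n}$ are linearly independent over $\F_p$ and $j$ runs through $k$ consecutive non-negative integers, then the Moore matrix $(y_a^{p^j})$ is invertible.
\item The field $\F_{p^n}$ has a normal basis over $\F_p$, and its trace form is non-degenerate.
\item By Newton's identities, in characteristic greater than $u$ a family of $u$ field elements is determined up to order by its first $u$ power sums.
\end{itemize}

We also need the following consequence of Chebotarev's theorem.

\begin{lemma}
\label{lem_cheb}
Let $\mathcal E\subset\Z[X]$ be a finite set of polynomials that are irreducible over $\Q$. There is a set of primes $p$ of positive density such that each $f\in\mathcal E$ with a root in $\F_p$ has a real root.
\end{lemma}
\begin{proof}
Let $E\subset\mathbb C$ be the splitting field of $\mathcal E$. By Chebotarev's theorem \cite{SL}, the unramified primes whose Frobenius class in $\operatorname{Gal}(E/\Q)$ contains complex conjugation have positive density. Discard those that divide the leading coefficient or the discriminant of some $f\in\mathcal E$. For the others, the number of roots of $f$ in $\F_p$ equals the number of complex roots fixed by a Frobenius element, which is the number of real roots.
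\end{proof}

\section{Main definitions and results}
\label{sec_general}

\begin{definition}
Let $G$ be a finite abelian group, let $W\subset\Z$ be non-empty, and let $d,m\in\N$.
\begin{enumerate}
\item $\s_{W,\le d}(G)$ is the least $n\in\N\cup\{\infty\}$ such that all sequences over $G$ of length at least $n$ have a $W$-weighted zero-subsum of length at most $d$.
\item $\Dav_{W,m}(G)$ is the least $n\in\N$ such that all sequences over $G$ of length at least $n$ have $m$ disjoint $W$-weighted zero-subsums.
\end{enumerate}
\end{definition}

Put $\rho_5=5/2$, $\rho_7=9/2$, and $\rho_d=d-2$ for all other $d\ge3$.

\begin{theorem}
\label{thm_full}
Let $0<\eps<1$. There is a set $\mathcal P$ of primes of positive density such that for each $d\ge3$, each $p\in\mathcal P$ with $p>d$, and all sufficiently large $r$,
\[
\s_{A,\le d}(C_p^r)\ge p^{(1-\eps)r/\rho_d}.
\]
In particular, for these $p$ and $r$,
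\[
p^{(1-\eps)r/2}\le \s_{A,\le4}(C_p^r)\le 2p^{r/2}+1.
\]
\end{theorem}

Since removing weights cannot decrease the constant, the last line also holds for every set of weights that contains $\pm1$ and no multiple of $p$. For $d=3$ some loss is unavoidable: by the theorem of Ellenberg and Gijswijt \cite{EG}, the exponent is less than $1$ for each fixed odd prime.

\begin{theorem}
\label{thm_generic}
Let $k,t\in\N$ and $0<\eps<1$. There is a non-zero polynomial $R\in\Z[X_1,\dots,X_k]$ with the following property. Let $w_1,\dots,w_k\in\Z$, let $W=\{\pm1,\pm w_1,\dots,\pm w_k\}$, and let $G$ be a non-trivial finite abelian group of order coprime to $R(w_1,\dots,w_k)$. Then
\[
|G|^{(1-\eps)/t}\le\s_{W,\le2t+1}(G)\le\s_{W,\le2t}(G)\le t|G|^{1/t}+1.
\]
\end{theorem}

For $G=C_p^r$ the hypothesis does not involve $r$. For every large prime $p$ it holds for all but $O_{k,t,\eps}(p^{k-1})$ of the $p^k$ choices of the weights modulo $p$.

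The upper bounds in both theorems are the usual sphere-packing bound.

\begin{lemma}
\label{lem_packing}
If $W$ contains $1$ and $-1$ modulo $\exp(G)$, then $\s_{W,\le2t}(G)\le t|G|^{1/t}+1$.
\end{lemma}
\begin{proof}
Consider a sequence of length $n\ge t$ with no $W$-weighted zero-subsum of length at most $2t$. Distinct sets of $t$ indices give distinct sums, so $(n/t)^t\le\binom nt\le|G|$.
\end{proof}

For both lower bounds we first work with polynomials, replacing scalars by indeterminates. The following familiar averaging argument then brings us back to the group.

\begin{lemma}
\label{lem_hash}
Let $e=\exp(G)>1$ and $b\in\N$. Let $Z\subset(\Z/e\Z)^b$ consist of fewer than $|G|$ vectors, each having an invertible coordinate. Then there is a homomorphism $\varphi\colon(\Z/e\Z)^b\to G$ that vanishes at no element of $Z$.
\end{lemma}
\begin{proof}
Choose the images of the standard generators independently and uniformly in $G$. For $z\in Z$ the element $\varphi(z)$ is uniformly distributed. So the expected number of zeros of $\varphi$ in $Z$ is $|Z|/|G|<1$.
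\end{proof}

\section{Cap sets over large prime fields}
\label{sec_caps}

Let $V$ be a vector space over $\F_p$ and let $\lambda\in\F_p\setminus\{0,1\}$. A \emph{$\lambda$-triple} is a triple $(x,y,z)$ in $V$ with $x\ne y$ and $z=x+\lambda(y-x)$; its three points are distinct. A cap set is a subset of $V$ without three distinct collinear points, that is, without a $\lambda$-triple for any $\lambda$. A product of cap sets is clearly a cap set.

\begin{proposition}
\label{prop_caps}
Let $0<\eps<1$. There is a set of primes $p$ of positive density such that $\F_p^n$ contains a cap set of size at least $p^{(1-\eps)n}$ whenever $n$ is sufficiently large in terms of $p$ and $\eps$.
\end{proposition}

The proof takes three lemmas. Its starting point is Behrend's observation \cite{Behrend} that a real line meets a sphere at most twice. Yekhanin \cite{Y} combined this with Chebotarev's theorem to exclude the reductions of a fixed finite list of algebraic ratios, and we use his argument for such ratios. Here, however, every ratio modulo $p$ has to be excluded, and the number of ratios grows with $p$.

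For $L\ge1$ and $N\ge2$ let $B(L,N)$ be the set of the $N^L$ polynomials in $\Z[X]$ of degree less than $L$ with coefficients in $[0,N-1]$. Put
\[
\Delta(L,N)=\{z-x-X(y-x)\colon x,y,z\in B(L,N)\}.
\]
The elements of this set have degree at most $L$ and coefficients of absolute value at most $2(N-1)$. Taking $y=x$ shows that it contains all differences of elements of $B(L,N)$.

\begin{definition}
Let $0<\eta<1$. An element $\lambda\in\F_p$ has an \emph{$\eta$-model} if there are $L\ge1$, $N\ge2$ and $\theta\in\R$ such that
\begin{enumerate}
\item[(a)] $1,\theta,\dots,\theta^{L-1}$ are linearly independent over $\Q$;
\item[(b)] each $g\in\Delta(L,N)$ with $g(\lambda)=0$ in $\F_p$ satisfies $g(\theta)=0$ in $\R$;
\item[(c)] the set $\Delta_\lambda=\{g(\lambda)\colon g\in\Delta(L,N)\}$ satisfies $|\Delta_\lambda|^{1-\eta}\le N^L$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem_model}
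Let $0<\eta<1$. There is a set of primes $p$ of positive density such that every element of $\F_p$ has an $\eta$-model.
\end{lemma}
\begin{proof}
Fix $L_0$ and $N_0\ge2$ with $(4N_0)^{(L_0+1)(1-\eta)}\le N_0^{L_0}$. Let $\mathcal E$ be the finite set of non-constant irreducible factors in $\Z[X]$ of the non-zero elements of $\Delta(L_0,N_0)$.

Let $f\in\mathcal E$ have degree $k$, leading coefficient $f_k$, and coefficients of absolute value at most $h$. Fix $N_f\ge2$ with $(8hN_f)^{1-\eta}\le N_f$. For $g\in\Delta(k,N_f)$ put
\[
g^*=f_kg-g_kf,
\]
where $g_k$ is the coefficient of $X^k$ in $g$. This polynomial has degree less than $k$ and coefficients of absolute value at most $4h(N_f-1)$. So there are at most $(8hN_f)^k$ possibilities for it. If $g^*\ne0$, it is coprime to $f$ over $\Q$, and we fix a non-zero integer in the ideal $(f,g^*)$ of $\Z[X]$.

Take the primes of Lemma \ref{lem_cheb}. Discard those that are at most $2N_0$, those dividing the leading coefficient of some $f\in\mathcal E$, and those dividing one of the finitely many integers just fixed. Let $p$ be a remaining prime and let $\lambda\in\F_p$.

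Suppose first that no non-zero element of $\Delta(L_0,N_0)$ vanishes at $\lambda$. Then $L_0$, $N_0$ and any transcendental $\theta$ form an $\eta$-model, since $|\Delta(L_0,N_0)|\le(4N_0)^{L_0+1}$.

Otherwise some non-zero element vanishes at $\lambda$. Its content is less than $p$, so $f(\lambda)=0$ for some $f\in\mathcal E$. By the choice of $p$, this $f$ has a real root $\theta$. We take $L=k=\deg f$ and $N=N_f$. Condition (a) holds as $f$ is irreducible. For $g\in\Delta(k,N_f)$ we have $f_kg(\lambda)=g^*(\lambda)$ and $f_kg(\theta)=g^*(\theta)$. The first identity gives (c). If $g(\lambda)=0$, then $f$ and $g^*$ have a common root modulo $p$. By the choice of $p$ this forces $g^*=0$, hence $g(\theta)=0$, which is (b).
\end{proof}

\begin{lemma}
\label{lem_oneratio}
Suppose $\lambda\in\F_p\setminus\{0,1\}$ has an $\eta$-model. For all sufficiently large $n$, the space $\F_p^n$ can be colored with at most $p^{2\eta n}$ colors so that no $\lambda$-triple is monochromatic.
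\end{lemma}
\begin{proof}
Let $L,N,\theta$ be the model, and put $B=B(L,N)$ and $Q=|\Delta_\lambda|$. As $0,1\in\Delta_\lambda$, we have $2\le Q\le p$. Let $b$ be maximal with $Q^b\le p^n$. By Lemma \ref{lem_hash} there is a linear map $\varphi\colon\F_p^b\to\F_p^n$ that vanishes at no non-zero element of $\Delta_\lambda^b$. For $x\in B^b$ let $x(\lambda)\in\F_p^b$ and $x(\theta)\in\R^b$ be the coordinatewise evaluations, and put $\pi(x)=\varphi(x(\lambda))$.

By the choice of $\varphi$ and by (b), for $x,y,z\in B^b$,
\begin{equation}
\label{eq_lift}
\pi(z)-\pi(x)=\lambda(\pi(y)-\pi(x))\quad\Longrightarrow\quad z(\theta)-x(\theta)=\theta(y(\theta)-x(\theta)).
\end{equation}
By (a) the map $x\mapsto x(\theta)$ is injective on $B^b$. The case $y=x$ of \eqref{eq_lift} shows that $\pi$ is injective as well.

The Euclidean norm of $x(\theta)$ depends only on how often each element of $B$ occurs in $x$. It is therefore constant on some $Y\subset B^b$ with $|Y|\ge|B|^b/(b+1)^{|B|}$. By \eqref{eq_lift}, a $\lambda$-triple in $\pi(Y)$ would give three distinct collinear points on a sphere in $\R^b$. So there is none. By (c), and since $b=O(n)$,
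\[
|\pi(Y)|\ge \frac{Q^{(1-\eta)b}}{(b+1)^{|B|}}\ge p^{(1-\eta)n-o(n)}.
\]

Let $\delta=|\pi(Y)|/p^n$, and let $M$ be the least integer greater than $\delta^{-1}n\log p$. The expected number of points missed by $M$ independent random translates of $\pi(Y)$ is $p^n(1-\delta)^M<1$. Hence some $M$ translates cover $\F_p^n$. None of them contains a $\lambda$-triple, and $M\le p^{2\eta n}$ for large $n$. We color each point by the first translate that contains it.
\end{proof}

Superimposing these colorings would multiply the loss $2\eta$ by $p-2$, which is useless. The next lemma avoids this. It is an analogue for triples of the theorem of Gargano, K\"orner and Vaccaro \cite{GKV} on the capacity of a family of graphs. Our proof places the ratios at the vertices of a convex polygon.

\begin{lemma}
\label{lem_polygon}
Let $V$ be a finite vector space over $\F_p$ and let $M\in\N$. Suppose that for each $\lambda\in\F_p\setminus\{0,1\}$ there is a map $\chi_\lambda\colon V\to\Z/M\Z$ that is constant on no $\lambda$-triple. Then for each $H\in\N$ the space $V^{H^2}$ contains a cap set of size at least $|V|^{H^2}/M^{(H+p^2)^2}$.
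\end{lemma}
\begin{proof}
Identify the ratios with the integers in $[2,p-1]$, and put $P_\mu=(\mu,\mu^2)\in\Z^2$. Index the factors of $V^{H^2}$ by $I=[1,H]^2$. For $v\in\Z^2$ and $x\in V^I$ put
\[
\Psi_v(x)=\sum_{\mu\colon v+P_\mu\in I}\chi_\mu(x_{v+P_\mu})\in\Z/M\Z.
\]
This sum is empty for all but at most $(H+p^2)^2$ points $v$. Hence there is a set $Y\subset V^I$ of the required size on which every $\Psi_v$ is constant.

Suppose that $Y$ contains a $\lambda$-triple $(x,y,z)$. The linear form $\psi(a,b)=b-2\lambda a$ on $\Z^2$ satisfies
\[
\psi(P_\mu)-\psi(P_\lambda)=(\mu-\lambda)^2.
\]
Among the $i\in I$ with $x_i\ne y_i$ choose one for which $\psi(i)$ is maximal, and put $v=i-P_\lambda$. If $\mu\ne\lambda$ and $j=v+P_\mu\in I$, then $\psi(j)>\psi(i)$, so $x_j=y_j$, and then also $z_j=x_j$. Thus all terms with $\mu\ne\lambda$ cancel in $\Psi_v(x)=\Psi_v(y)=\Psi_v(z)$. What remains is $\chi_\lambda(x_i)=\chi_\lambda(y_i)=\chi_\lambda(z_i)$. Since $(x_i,y_i,z_i)$ is a $\lambda$-triple, this is a contradiction.
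\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_caps}]
Let $p$ be one of the primes of Lemma \ref{lem_model} for $\eta=\eps/5$. By Lemma \ref{lem_oneratio} we can fix $n_0$ such that Lemma \ref{lem_polygon} applies to $V=\F_p^{n_0}$ with $M=\lfloor p^{2\eta n_0}\rfloor$. Fix $H$ with $(H+p^2)^2\le2H^2$, and put $n_1=n_0H^2$. We obtain a cap set of size at least $p^{(1-4\eta)n_1}$ in $\F_p^{n_1}$. The product of $\lfloor n/n_1\rfloor$ copies of it embeds in $\F_p^n$, and has at least $p^{(1-5\eta)n}$ elements for large $n$.
\end{proof}

\section{Lower bounds for $\s_{A,\le d}(C_p^r)$}
\label{sec_full}

In this section we prove Theorem \ref{thm_full}. We look for maps under which every short linear relation contains a collinear triple.

\begin{definition}
A map $F\colon V\to U$ between finite vector spaces over $\F_p$ is \emph{$d$-aligning} if the following holds. Whenever
\begin{equation}
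\label{eq_rel}
\sum_{i=1}^lc_iF(x_i)=0
\end{equation}
with $1\le l\le d$, distinct $x_i\in V$ and non-zero $c_i\in\F_p$, three of the $x_i$ are collinear.
\end{definition}

If $F$ is $d$-aligning and $Y\subset V$ is a cap set, then the sequence of the $F(x)$ with $x\in Y$ has no $A$-weighted zero-subsum of length at most $d$. Hence
\begin{equation}
\label{eq_align}
\s_{A,\le d}(C_p^r)>|Y|\qquad\text{for all }r\ge\dim U.
\end{equation}
The map $x\mapsto(1,x)$ is $3$-aligning. For general $d$ we have the following result of Yekhanin and Dumer.

\begin{lemma}
\label{lem_YD}
Let $d\ge3$, and let $p>d-2$ and $n>(d-2)!$ be primes. The map $\F_{p^n}\to\F_p\oplus\F_{p^n}^{d-2}$ given by $x\mapsto(1,x,\dots,x^{d-2})$ is $d$-aligning.
\end{lemma}
\begin{proof}
By Vandermonde's determinant there is no relation \eqref{eq_rel} with $l<d$. For $l=d$, Theorem 4 of \cite{YD}, applied with distance $d+1$, states that all the $x_i$ lie on one line.
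\end{proof}

For small $d$ we use quadratic maps. The next lemma rests on the method by which optimal rank-metric codes of symmetric matrices are constructed, see Schmidt \cite{Schmidt}.

\begin{lemma}
\label{lem_quad}
Let $n\ge d\ge4$ with $n+d$ odd, and let $K=\F_{p^n}$. There is a map $F\colon K\to U$ with $\dim U=1+dn/2$ such that every relation \eqref{eq_rel} has the following properties.
\begin{enumerate}
\item $\sum_ic_i\alpha(x_i)\beta(x_i)=0$ for all affine maps $\alpha,\beta\colon K\to\F_p$.
\item We have $l\ge4$, and the affine span of the $x_i$ has dimension at most $\lfloor l/2\rfloor-1$.
\end{enumerate}
In particular, $F$ is $d$-aligning if $d\in\{4,5\}$.
\end{lemma}
\begin{proof}
The interval $J=[(n-d+3)/2,(n+d-3)/2]$ has $d-2$ elements and is invariant under $j\mapsto n-j$. Put
\[
F(x)=\bigl(1,\ x,\ (x^{1+p^j})_{j\in J,\ j\le n/2}\bigr).
\]
If $n$ is even, the entry with $j=n/2$ lies in $\F_{p^{n/2}}$. So for either parity the values lie in a space of dimension $1+n+(d-2)n/2$.

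Consider a relation \eqref{eq_rel}. Then $\sum_ic_i=0$, so $l\ge2$, and $\sum_ic_ix_i=0$. Moreover, as $(x^{1+p^j})^{p^{n-j}}=x^{1+p^{n-j}}$,
\begin{equation}
\label{eq_allj}
\sum_ic_ix_i^{1+p^j}=0\qquad\text{for all }j\in J.
\end{equation}
In $K\otimes_{\F_p}K$, the first two equations give
\[
T:=\sum_{i=1}^lc_i\,x_i\otimes x_i=\sum_{i=1}^{l-1}c_i(x_i-x_l)\otimes(x_i-x_l).
\]
They also give $\sum_{i<l}c_i(x_i-x_l)=0$. So the span of the $x_i-x_l$ has a basis $y_1,\dots,y_k$ with $k\le l-2\le|J|$, and $T=\sum_{a=1}^ky_a\otimes z_a$ with certain $z_a\in K$. Applying the linear map $y\otimes z\mapsto y^{p^j}z$ and using \eqref{eq_allj}, we get $\sum_ay_a^{p^j}z_a=0$ for all $j\in J$. The Moore matrix is invertible, so all $z_a$ vanish and $T=0$. This gives (1) for linear $\alpha$ and $\beta$. Together with the first two equations it gives (1) in general.

The vectors $(\alpha(x_1),\dots,\alpha(x_l))$, with $\alpha$ affine, form a subspace of $\F_p^l$ whose dimension exceeds that of the affine span by one. By (1) it is totally isotropic for the non-degenerate bilinear form $\sum_ic_iu_iv_i$, so its dimension is at most $\lfloor l/2\rfloor$. The affine span contains two distinct points, and hence $l\ge4$.
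\end{proof}

\begin{lemma}
\label{lem_seven}
Let $p\ge5$ and let $n\ge8$ be even. There is a $7$-aligning map from $K=\F_{p^n}$ to a space of dimension at most $9n/2+4$.
\end{lemma}
\begin{proof}
Choose $n'\in\{n+1,n+3\}$ coprime to $6$, and an injective $\F_p$-linear map $\iota\colon K\to\F_{p^{n'}}$. To the map of Lemma \ref{lem_quad} for $d=7$ append the entry $\iota(x)^3$.

Suppose there is a relation \eqref{eq_rel} in which no three points are collinear. By Lemma \ref{lem_quad} the points span an affine plane. Write $x_i=x_1+a_iu+b_iv$ with $a_i,b_i\in\F_p$ and linearly independent $u,v$. By the same lemma, $\sum_ic_iP(a_i,b_i)=0$ for each polynomial $P$ over $\F_p$ of degree at most $2$. Therefore
\[
0=\sum_ic_i\iota(x_i)^3=g(\iota(u),\iota(v)),\qquad\text{where } g(X,Y)=\sum_ic_i(a_iX+b_iY)^3.
\]
If $g\ne0$, then $\iota(u)/\iota(v)$ has degree at most $3$ over $\F_p$. This degree divides $n'$, so it is $1$, contrary to the independence of $u$ and $v$.

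Thus $g=0$. Since $p\ge5$, it follows that $\sum_ic_iP(a_i,b_i)=0$ for each $P$ of degree at most $3$. The at most six points $x_2,\dots,x_l$ can be covered by three lines, each through two of them. None of these lines contains $x_1$. Taking for $P$ the product of their equations gives $c_1=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_full}]
Let $\mathcal P$ be the set of primes of Proposition \ref{prop_caps} for $\eps/2$. We have constructed $d$-aligning maps from $\F_p^n$ to spaces of dimension at most $\rho_dn+4$. They exist for all $n$ if $d=3$, for all large $n$ of one parity if $d\in\{4,5,7\}$, and for all large primes $n$ otherwise. Take the largest such $n$ with $\rho_dn+4\le r$. Then $n=(1-o(1))r/\rho_d$, in the last case by the prime number theorem. By \eqref{eq_align}, for large $r$,
\[
\s_{A,\le d}(C_p^r)>p^{(1-\eps/2)n}\ge p^{(1-\eps)r/\rho_d}.
\]
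The upper bound for $d=4$ is Lemma \ref{lem_packing}.
\end{proof}

We end the section with a consequence for codes that need not be linear. Let $M_q(n,d)$ be the largest size of a code of length $n$ and minimal distance $d$ over $q$ symbols. As in \cite{YD}, put
\[
c(q,d)=\liminf_{n\to\infty}\frac{n-\log_qM_q(n,d)}{\log_qn}.
\]
The bound $c(q,d)\le d-3$ of \cite{Y} gives $3$ and $5$ at distances six and eight.

\begin{corollary}
For every integer $q\ge2$ we have $c(q,6)\le5/2$ and $c(q,8)\le9/2$.
\end{corollary}
\begin{proof}
For each $\eps$, Theorem \ref{thm_full} gives a prime $p\ge q$ with $c(p,d+1)\le\rho_d/(1-\eps)$. By \cite[Lemma 2]{YD}, the coefficient $c(q,d+1)$ is non-decreasing in $q$.
\end{proof}

\section{All constrained Davenport constants for generic weights}
\label{sec_generic}

For the weights $\pm1$, the sphere-packing exponent is reached by the classical constructions of sets with distinct $t$-fold sums \cite{BC}, for instance by power sums in a finite field. Multiplying a term by a further weight destroys the argument, whereas applying a field automorphism to it does not. We therefore arrange that each weight acts as an automorphism. A similar use of the multiplier $2$ of Singer difference sets, for $t=2$, is due to Lazebnik and Verstra\"ete \cite{LV}.

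We first treat the weights as indeterminates $X_1,\dots,X_k$, and we put $X_0=1$.

\begin{lemma}
\label{lem_shift}
Let $k,t,b,D\in\N$, let $q>t$ be a prime, and put $n=bD^k$. There is a family $(F_x)_{x\in Y}$ in $\Z[X_1,\dots,X_k]^{1+bt}$, with $|Y|\ge q^n/n$, that has the following properties.
\begin{enumerate}
\item Each coordinate of each $F_x$ has degree at most $D$ in every variable, and coefficients in $[0,q-1]$.
\item If $1\le l\le2t+1$, the elements $x_1,\dots,x_l\in Y$ are distinct, $\kappa_i\in\{\pm1\}$ and $j_i\in[0,k]$, then $\sum_{i=1}^l\kappa_iX_{j_i}F_{x_i}\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K=\F_{q^n}$, let $\sigma(y)=y^q$, and let $Y$ be a set of representatives of the orbits of $\sigma$ on $K$. Then $|Y|\ge q^n/n$. Put $\tau_0=\mathrm{id}$ and $\tau_j=\sigma^{bD^{j-1}}$ for $j\in[1,k]$.

Let $\beta$ generate a normal basis of $K$, and let $\xi(y)\in[0,q-1]$ represent $\Tr_{K/\F_q}(\beta y)$. If $\xi(\sigma^iy)=0$ for all $i$, then $y$ is orthogonal to all conjugates of $\beta$, so $y=0$.

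For $e\in\Z^k$ put $\nu(e)=b\sum_{j=1}^ke_jD^{j-1}$. For $a\in[0,b-1]$ and $y\in K$ define
\[
P_a(y)=\sum_{e\in[0,D]^k}\xi\bigl(\sigma^{a-\nu(e)}y\bigr)X_1^{e_1}\cdots X_k^{e_k}.
\]
For $e\in[1,D]^k$ and $j\in[0,k]$, the coefficient of $X_1^{e_1}\cdots X_k^{e_k}$ in $X_jP_a(y)$ is $\xi(\sigma^{a-\nu(e)}\tau_jy)$. As $a$ runs through $[0,b-1]$ and $e$ through $[1,D]^k$, the number $a-\nu(e)$ runs through $n$ consecutive integers. Since $\xi$ is additive modulo $q$, comparing these coefficients shows, for $y_1,\dots,y_l\in K$, that
\begin{equation}
\label{eq_shift}
\sum_i\kappa_iX_{j_i}P_a(y_i)=0\ \text{ for all }a\quad\Longrightarrow\quad\sum_i\kappa_i\tau_{j_i}(y_i)=0.
\end{equation}

Now let
\[
F_x=\Bigl(1,\ \bigl(P_a(x^h)\bigr)_{a\in[0,b-1],\,h\in[1,t]}\Bigr).
\]
Property (1) is clear. Suppose that a sum as in (2) vanishes. Setting all variables equal to $1$ in its first coordinate gives $\sum_i\kappa_i=0$. So $l=2u$ with $1\le u\le t$, and each sign occurs $u$ times. The elements $z_i=\tau_{j_i}(x_i)$ lie in distinct orbits, so they are distinct. By \eqref{eq_shift} with $y_i=x_i^h$,
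\[
\sum_{\kappa_i=1}z_i^h=\sum_{\kappa_i=-1}z_i^h\qquad\text{for }h\in[1,t].
\]
Since $q>t$, Newton's identities show that the two families agree up to order. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_generic}]
The middle inequality is trivial and the last one is Lemma \ref{lem_packing}. For the first, choose $D$ and a prime $q>t$ so large that
\[
q^{D^k}\ge Q^{1-\eps/2},\qquad\text{where } Q=\bigl((4t+2)q\bigr)^{(D+2)^k}.
\]
Let $\mathcal B$ be the set of polynomials in $\Z[X_1,\dots,X_k]$ of degree at most $D+1$ in each variable, with coefficients of absolute value at most $(2t+1)(q-1)$. Then $|\mathcal B|\le Q$. Put
\[
R=n_0!\prod_{f\in\mathcal B\setminus\{0\}}f,
\]
where $n_0\ge Q^{1+t}$ will be chosen in terms of $k$, $t$ and $\eps$.

Let $w=(w_1,\dots,w_k)$ and $G$ be as in the theorem. Then $|G|>n_0$, and $f(w)$ is invertible modulo $\exp(G)$ for each non-zero $f\in\mathcal B$. Let $b\ge1$ be maximal with $Q^{1+bt}\le|G|$. Evaluating the non-zero elements of $\mathcal B^{1+bt}$ at $w$ gives fewer than $|G|$ vectors modulo $\exp(G)$, each with an invertible coordinate. By Lemma \ref{lem_hash} there is a homomorphism $\varphi$ to $G$ that vanishes at none of them.

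Take the family of Lemma \ref{lem_shift}, and consider the sequence of the $\varphi(F_x(w))$ with $x\in Y$. Each of its $W$-weighted subsums of length between $1$ and $2t+1$ has the form $\varphi(F(w))$, where $F$ is a sum as in part (2) of that lemma. This $F$ is a non-zero element of $\mathcal B^{1+bt}$, so the subsum is not $0$.

Finally, $Q^b\ge|G|^{1/t}Q^{-2}$ by the maximality of $b$, and $b\le\log_2|G|$. Hence
\[
\s_{W,\le2t+1}(G)>|Y|\ge\frac{Q^{(1-\eps/2)b}}{bD^k}\ge\frac{|G|^{(1-\eps/2)/t}}{Q^2D^k\log_2|G|}.
\]
If $n_0$ is large enough, the right-hand side is at least $|G|^{(1-\eps)/t}$.
\end{proof}

The theorem is of interest already for cyclic groups. Fix integers $w_j$ with $R(w)\ne0$, and apply it to $C_p$ for a prime $p$ between $N/2$ and $N$. For all large $N$ we get a set of $\gg N^{(1-\eps)/t}$ integers in $[1,N]$ containing no solution in distinct elements of any homogeneous linear equation with at most $2t+1$ variables and coefficients in $W$. Problems of this kind were studied by Ruzsa \cite{Ruzsa}.

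\section{Some asymptotic results for the multi-wise constants}
\label{sec_multi}

The link between the two families of constants, established in \cite[Section 3]{MOSS}, turns our bounds into asymptotic formulas. We use it in the following form.

\begin{lemma}
\label{lem_multi}
Let $t,m\in\N$, and suppose that $W$ contains $1$ and $-1$ modulo $\exp(G)$. If $(2t+2)m\le\s_{W,\le2t+1}(G)$, then
\[
0\le\Dav_{W,m}(G)-(2t+2)m\le(t+1)|G|^{1/(t+1)}.
\]
\end{lemma}
\begin{proof}
By hypothesis, some sequence of length $(2t+2)m-1$ has only $W$-weighted zero-subsums of length at least $2t+2$. It cannot have $m$ disjoint ones. Conversely, from a sequence of length $(2t+2)(m-1)+\s_{W,\le2t+2}(G)$ we can remove $m$ times in succession a zero-subsum of length at most $2t+2$. Lemma \ref{lem_packing} completes the proof.
\end{proof}

\begin{theorem}
Let $\alpha\in(1/3,2/5)\cup(1/2,1)$. There is a set of primes $p$ of positive density such that, with $m=\lceil p^{\alpha r}\rceil$ and as $r\to\infty$,
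\[
\Dav_{A,m}(C_p^r)\sim
\begin{cases}
4m&\text{if }1/2<\alpha<1,\\
6m&\text{if }1/3<\alpha<2/5.
\end{cases}
\]
\end{theorem}
\begin{proof}
Let $t=1$ in the first case and $t=2$ in the second. Choose $\eps$ with $(1-\eps)/\rho_{2t+1}>\alpha$. By Theorem \ref{thm_full}, Lemma \ref{lem_multi} applies for large $r$. Its error term is $o(m)$, because $\alpha>1/(t+1)$.
\end{proof}

For generic weights we can treat every $\alpha\in(0,1)$ that is not the reciprocal of an integer.

\begin{theorem}
Let $k\in\N$, and let $0<\alpha<1$ with $1/\alpha\notin\N$. There is a non-zero polynomial $R\in\Z[X_1,\dots,X_k]$ with the following property. Let $W=\{\pm1,\pm w_1,\dots,\pm w_k\}$, let $G$ be a non-trivial finite abelian group of order coprime to $R(w_1,\dots,w_k)$, and let $m=\lceil|G|^\alpha\rceil$. Then
\[
\Dav_{W,m}(G)=2\lceil1/\alpha\rceil m+O_\alpha\bigl(|G|^{1/\lceil1/\alpha\rceil}\bigr),
\]
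and the error term is $o(m)$ as $|G|\to\infty$.
\end{theorem}
\begin{proof}
Let $t=\lfloor1/\alpha\rfloor$, so that $1/(t+1)<\alpha<1/t$. Choose $\eps$ with $(1-\eps)/t>\alpha$, and take the polynomial of Theorem \ref{thm_generic}. After multiplying it by a large factorial, we may assume that $|G|$ is so large that $(2t+2)m\le|G|^{(1-\eps)/t}$. Now Lemma \ref{lem_multi} applies.
\end{proof}

For $G=C_p^r$ and small $\alpha$, the main term is $(2+O(\alpha))\,rm\log p/\log m$. Of the two expressions $rm\log p/\log m$ and $2rm\log p/\log m$ that occur in \cite[Section 7]{MOSS}, it is thus the larger one that describes generic weights when $m$ is exponential in $r$. This does not contradict the expectation expressed there that the smaller one is correct for the full set of weights when $r$ tends to infinity first.

\end{document}
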